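\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\ot}{\otimes}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{\bf Conormal series and the Kodaira dimension of families of curves with many moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Effective divisors of small slope show that a general curve of large genus $g$ cannot be
written down in terms of free parameters. They do not say how many moduli such a description
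can reach. Here we prove that when $g$ is large, a smooth projective variety of dimension at
least $19g/7$ that carries a family of stable curves of maximal variation is of general type.
The same holds for any family with smooth total space and reduced fibers in codimension one.
Trigonal curves show that $19/7$ cannot be replaced by a constant less than or equal to $2$.
The proof treats the conormal space of the family as a bicanonical linear series. We bound the
multiplicities of its members using period coordinates, and combine the resulting degree
estimate with a slope inequality derived from higher Gaussian maps.
\end{abstract}

\section{Introduction: Severi's problem and subvarieties of $\Mbar_g$}

One of the oldest questions about algebraic curves is how many moduli a family of genus $g$
can have if its members depend on free parameters. Severi expected the answer $3g-3$. Harris,
Mumford and Eisenbud \cite{HM,EH} showed that $\Mbar_g$ is in fact of general type for
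$g\geq 24$. The same is now known for $g=22,23$ \cite{FJP} and $g=19,20$ \cite{Fa}, whereas
$\Mbar_{16}$ is uniruled \cite{FV}. The general type results rest on effective divisors of
small slope, and the search for these has produced many constructions, among them Cotterill's
secant plane divisors \cite{C}. Bakker and Grushevsky \cite{BG} have recently shown that the
least slope tends to zero as $g$ grows.

These theorems imply that a rationally parametrized family has positive codimension in
$\mc{M}_g$. They give no further bound, since the family may lie inside every divisor that is
used. The classical examples, on the other hand, have only $2g+O(1)$ moduli. In this paper we
bound the codimension from below by a definite multiple of $g$.

We work over $\mb{C}$. Let $Y$ be a smooth projective variety. A {\it reduced family of genus
$g$ over $Y$} is a flat projective morphism
\[
\pi:\mc{X}\ra Y^\circ
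\]
in which $Y^\circ\subset Y$ is open with complement of codimension at least two, $\mc{X}$ is
smooth, and the fibers are connected reduced curves of arithmetic genus $g$. It has {\it
maximal variation} if the moduli map $Y\dashrightarrow\mc{M}_g$ is generically finite onto its
image. A generically smooth family of stable curves over $Y$ yields a reduced family. Indeed,
outside a subset of codimension two in $Y$ its total space has transverse singularities of
type $A$, and resolving these inserts reduced chains of rational curves in the fibers.

\begin{thm}\label{main}
Let $g\geq 2\cdot 10^9$. If a smooth projective variety $Y$ carries a reduced family of genus
$g$ and of maximal variation, and
\[
\dim Y\geq \frac{19}{7}\,g,
\]
then $Y$ is of general type.
\end{thm}

Restricting to a general linear subspace gives the following quantitative answer to Severi's
question.

\begin{cor}\label{severi}
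For $g\geq 2\cdot 10^9$ and any $N$, the curves in a reduced family of genus $g$ over
$\mb{P}^N$ depend on fewer than $19g/7$ moduli.
\end{cor}

The trigonal curves in a linear system on $\mb{F}_0$ or $\mb{F}_1$ form a reduced family over a
projective space with $2g+1$ moduli. So the best possible constant lies between $2$ and
$19/7$. We expect it to be $2$, and we fall short of proving this. Nor do we treat families
that have non-reduced fibers along a divisor. In particular, Theorem~\ref{main} is not a
statement about arbitrary subvarieties of the coarse moduli space. We have not tried to
optimize the bound on $g$.

For comparison, the base of a {\it smooth} family of maximal variation is always of {\it log}
general type \cite{VZ,CP}, whatever its dimension. The difficulty in Theorem~\ref{main} lies in
dispensing with the discriminant. We know of no published result that does so in codimension
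growing linearly with $g$.

\subsection{Roadmap}
Our overall strategy, which is to control the canonical class of a subvariety by bounding its
conormal bundle, is the one used by Ein and Voisin for subvarieties of hypersurfaces
\cite{E,V}. In Section~\ref{families} we reduce Theorem~\ref{main} to a numerical statement
about one-parameter families. As in \cite{C}, each fiber of such a family carries a linear
series. Here it is the {\it conormal series}, made up of the quadratic differentials that
annihilate the tangent space of $Y$.

In Section~\ref{zeroes} we show that if $Y$ has large dimension, then {\it every} member of the
conormal series has many distinct zeroes (Theorem~\ref{manyzeroes}). The argument uses period
coordinates \cite{Ve}, and the fact that they identify the symplectic form on $T^*\mc{M}_g$
with an intersection form; for the latter, see \cite{BKN}. In Section~\ref{degree} we turn this
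into an upper bound for the degree of the conormal series, by means of the adjunction and Hodge
index arguments familiar from Arakelov theory.

In Section~\ref{gaussian} we prove that families whose general fiber has large gonality and no
extra correspondences have slope at most $6+o(1)$ (Theorem~\ref{slope}). Without these
hypotheses the sharp bound is $8+4/g$ \cite{CH,X}. We obtain surjectivity of Gaussian maps from
a vanishing theorem on $C\times C$, following \cite{BEL}; the use of a Gaussian map to produce
a divisor of small slope goes back to \cite{CU}. Section~\ref{conclusion} completes the proof
of Theorem~\ref{main}.

\section{One-parameter families of curves with conormal series}\label{families}

Fix a reduced family $\pi:\mc{X}\ra Y^\circ$ of genus $g\geq 4$ and of maximal variation, and set
\[
n=\dim Y,\qquad c=3g-3-n .
\]
We may delete closed subsets of codimension two from $Y^\circ$ at will. So we may assume that
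$\pi$ is relatively minimal, since contracting $(-1)$-curves leaves the fibers reduced, and
that its singular fibers lie over a smooth divisor $\De\subset Y^\circ$. Let
$\mc{X}'\ra\mc{X}$ be a modification, trivial over $Y^\circ\setminus\De$, such that $\mc{X}'$
is smooth and the preimage of $\De$ has simple normal crossings. By generic smoothness, we may
assume that every stratum of this preimage is smooth over $\De$.

Let $\Lambda$ be the divisor class on $Y$ that extends $c_1(\pi_*\om_\pi)$. It is the sum of an
effective $\mb{Q}$-divisor and the pullback of the Hodge class of $\Mbar_g$. By Torelli's
theorem and the ampleness of the Hodge class on the Satake compactification, $\Lambda$ is big.

\subsection{Test curves}
A {\it test curve} is a nonconstant morphism $B\ra Y^\circ$ from a smooth connected projective
curve, whose image contains a very general point of $Y$, and along which $\De$ pulls back to a
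reduced divisor. Pulling back $\mc{X}$ and $\mc{X}'$ gives smooth fibered surfaces
\[
f:S\ra B,\qquad f':S'\ra B,
\]
and a birational morphism $\varsigma:S'\ra S$. The fibration $f$ is relatively minimal and has
reduced fibers, while the fibers of $f'$ have simple normal crossings.

Let $F$ denote the class of a fiber, and let $K=K_{S/B}$ and $K'=K_{S'/B}$. The divisor $K$ is
nef \cite{Be}. For $b\in B$, let $e_b$ be the sum of the Milnor numbers of the fiber of $f$
over $b$. The invariants we need are
\[
\la=\deg f_*\om_f=\Lambda\cdot B,\qquad \ka=K^2,\qquad \de=\sum_b e_b,\qquad
t=\#\{b: e_b=1\}.
\]
Thus $t$ counts the fibers whose only singularity is one node. Noether's formula reads
$12\la=\ka+\de$. The bundle $\mc{P}=f_*\om_f^{2}$ has rank $3g-3$ and degree $\la+\ka$.

\begin{lem}\label{testcurves}
If $Y$ is not of general type, then for every $\eta>0$ there is a test curve with
$K_Y\cdot B<\eta\,\Lambda\cdot B$.
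\end{lem}

\begin{proof}
If $K_Y$ is not pseudoeffective, then $Y$ is uniruled \cite{BDPP}. A very general free rational
curve avoids $Y\setminus Y^\circ$, is transverse to $\De$, and has $K_Y\cdot B<0$
\cite[II.3]{Ko}.

Now suppose that $K_Y$ is pseudoeffective but not big. Fix an ample $\mb{Q}$-divisor $A$ such
that $\Lambda-A$ is effective. For rational $\epsilon>0$, the big divisor $K_Y+\epsilon A$ has an
ample model \cite{BCHM}. This is a birational contraction $Y\dashrightarrow Y_\epsilon$ onto a
normal projective variety, on which $K_Y+\epsilon A$ pushes forward to an ample divisor $H$ with
$H^n=\mbox{vol}(K_Y+\epsilon A)$. Outside codimension two, $Y_\epsilon$ is isomorphic to an open
subset of $Y^\circ$. So a very general complete intersection $B$ of high multiples of $H$ is a
test curve. Computing on a common resolution and applying the Khovanskii--Teissier inequality,
we find
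\[
\frac{K_Y\cdot B}{\Lambda\cdot B}\leq\frac{(K_Y+\epsilon A)\cdot B}{A\cdot B}
=\frac{H^n}{A\cdot H^{n-1}}\leq\biggl(\frac{H^n}{A^n}\biggr)^{1/n}.
\]
The right side tends to zero with $\epsilon$, by continuity of the volume.
\end{proof}

\subsection{The conormal series}
For general $y\in Y$, with fiber $C_y$, the dual of the Kodaira--Spencer map is a surjection
$H^0(C_y,K_{C_y}^2)\ra T_y^*Y$. Its kernel $N_y$, of dimension $c$, is the conormal series.
Along a test curve, these kernels are the general fibers of a subbundle $\mc{N}\subset\mc{P}$.

\begin{prop}\label{adjunction}
Every test curve satisfies
\[
K_Y\cdot B\geq \la+\ka-\deg\mc{N}-t-\frac34(\de-t).
\]
Moreover, if $e_b=1$, then every local section of $\mc{N}$ near $b$, viewed as a section of
$\om_f^2$, vanishes at the node of the fiber over $b$.
\end{prop}

\begin{proof}
Let $F'_b$ be the fiber of $f'$ over $b$, and set $D_b=F'_b-(F'_b)_{\rm red}$ and $D=\sum_b D_b$.
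The morphism $\mc{X}'\ra Y^\circ$ is log smooth. Its logarithmic cotangent sequence restricts on
$S'$ to an extension of $\mc{O}_{S'}(K'-D)$ by the pullback of $\Omega_Y(\log\De)$. Twist by
$K'$ and push forward. Since $R^1f'_*\mc{O}(K')=\mc{O}_B$, the connecting homomorphism is a map
\begin{equation}\label{logKS}
\mc{W}:=f'_*\mc{O}(2K'-D)\longrightarrow\Omega_Y(\log\De)|_B .
\end{equation}
It is generically the dual Kodaira--Spencer map. Here $\mc{W}$ is a subsheaf of
$f'_*\mc{O}(2K')=\mc{P}$; let $\ell_b$ be its colength at $b$. The sheaf
$\mc{W}/(\mc{W}\cap\mc{N})$ has colength at most $\sum\ell_b$ in $\mc{P}/\mc{N}$, and
\eqref{logKS} embeds it in a bundle of the same rank. Hence
\begin{equation}\label{rawbound}
K_Y\cdot B\geq\la+\ka-\deg\mc{N}-\sum_{e_b>0}(1+\ell_b).
\end{equation}

We claim that $\ell_b\leq e_b/2$. Because the fibers of $f$ are reduced, $D_b$ is
$\varsigma$-exceptional. The divisor $L=K'+\varsigma^*K-D_b$ satisfies $L\leq 2K'-D_b$, and
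$R^1f'_*\mc{O}(L)$ is a torsion sheaf. So Riemann--Roch gives
\[
\la+\ka-\ell_b\geq\deg f'_*\mc{O}(L)\geq\la+\tfrac12L\cdot(L-K')
=\la+\ka-\tfrac12(K'\cdot D_b-D_b^2).
\]
Suppose that $\varsigma$ contracts $\beta$ curves over $b$, and that $(F'_b)_{\rm red}$ has $\nu$
nodes. The topological Euler characteristic of $F'_b$ exceeds that of a smooth fiber by
$e_b+\beta$. By adjunction, the same excess equals $K'\cdot D_b-D_b^2+\nu$. As $F'_b$ is connected
and has more than $\beta$ components, we have $\nu\geq\beta$. Thus
$K'\cdot D_b-D_b^2\leq e_b$, which proves the claim.

Next, $\ell_b=0$ whenever $e_b\leq2$. In that case the fiber has only nodes and ordinary cusps,
so its log canonical threshold is at least $5/6$. An exceptional curve of multiplicity
$\mu\geq2$ in $F'_b$ therefore has discrepancy $\alpha\geq\frac56\mu-1$, and so
$2\alpha\geq\mu-1$. Hence $2K'-D_b\geq 2\varsigma^*K$.

It follows that $1+\ell_b=1$ if $e_b=1$, and that $1+\ell_b\leq\frac34e_b$ if $e_b\geq2$.
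Substituting in \eqref{rawbound} gives the first assertion.

If $e_b=1$, then the fiber is stable and $\mc{W}=\mc{P}$ near $b$. Since $\mc{X}$ is smooth, a
local equation for $\De$ is a smoothing parameter for the node. On $\Mbar_g$, the bundle of
quadratic differentials is the logarithmic cotangent bundle, and the residue along the boundary
is evaluation at the node \cite[\S2]{HM}. A section of $\mc{N}$ maps to zero under
\eqref{logKS}. In particular its image has residue zero, so the section vanishes at the node.
\end{proof}

\section{Zeroes of conormal differentials}\label{zeroes}

An arbitrary $c$-dimensional space of quadratic differentials may have members with very few
distinct zeroes. The conormal series cannot, because it annihilates an integrable distribution.

\begin{thm}\label{manyzeroes}
There is a dense Zariski open subset of $Y$, at each point $y$ of which the following holds.
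If a nonzero differential $q\in N_y$ has $k_1$ zeroes of odd order and $k_2$ zeroes of even
order, then
\[
k_1+2k_2\geq 2(n-g+2).
\]
\end{thm}

\begin{proof}
The pairs $(y,q)$ for which $q$ has prescribed orders of vanishing form a constructible subset
of the conormal bundle. There are finitely many such subsets, and we may discard those that do
not dominate $Y$. Each remaining one admits a holomorphic section $y\mapsto q_y$ over some small
ball $U\subset Y$ on which the Kodaira--Spencer map is injective. Then
\[
(y,s)\longmapsto(C_y,s^2q_y)
\]
is an immersion of $U\times\mb{C}^*$ into a stratum of quadratic differentials.

Let $\rho:\widehat{C}\ra C$ be the canonical double cover attached to $q$, on which
$\rho^*q=\phi^2$ for a holomorphic one-form $\phi$. It is branched at the zeroes of odd order.
Set $\iota=1$ if $\widehat{C}$ is disconnected, and $\iota=0$ otherwise. Let
$\widehat{\Sigma}$ be the preimage of the set of zeroes of $q$, and let a superscript $-$ denote
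anti-invariant cohomology. Then
\[
\dim H^1(\widehat{C})^-=2(g-1+\iota)+k_1,
\]
while the kernel of $H^1(\widehat{C},\widehat{\Sigma})^-\ra H^1(\widehat{C})^-$ is
$H^0(\widehat{\Sigma})^-/H^0(\widehat{C})^-$, of dimension $k_2-\iota$.

The class of $\phi$ in $H^1(\widehat{C},\widehat{\Sigma})^-$ gives local coordinates on the
stratum \cite{Ve}. Consequently, the absolute period map
\[
p:U\times\mb{C}^*\ra H^1(\widehat{C})^-,\qquad p(y,s)=s[\phi_y],
\]
has rank at least $n+1-(k_2-\iota)$.

Let $\langle\ ,\ \rangle$ be the intersection form, which is symplectic on
$H^1(\widehat{C})^-$. We claim that the one-form $\langle p,dp\rangle$ vanishes. In the direction
of $s$ this is clear. A tangent vector to $U$ has Kodaira--Spencer classes
$\xi\in H^1(T_C)$ and $\widehat{\xi}\in H^1(T_{\widehat{C}})$, and these have the same image in
$H^1(\rho^*T_C)$. Modulo holomorphic forms, the derivative of $[\phi]$ along this vector is
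$\widehat{\xi}\cup\phi$. Its pairing with $\phi$ is a constant multiple of
\[
\widehat{\xi}(\phi^2)=2\,\xi(q),
\]
which is zero because $q$ is conormal. This proves the claim.

Differentiating gives $\langle dp,dp\rangle=0$. So the image of $dp$ is isotropic, and
\[
n+1-(k_2-\iota)\leq g-1+\iota+\tfrac12k_1 . \qedhere
\]
\end{proof}

\noindent{\bf NB:} The bound is attained along the hyperelliptic locus, where $n=2g-1$. There
the conormal series consists of the anti-invariant quadratic differentials, and those that
vanish only at Weierstrass points have $k_1=2g+2$ and $k_2=0$.

\section{The degree of the conormal series}\label{degree}

\begin{prop}\label{conormal}
If $c\leq\frac27(g-1)$, then every test curve satisfies
\[
\deg\mc{N}\leq\frac17\bigl(1.459\,\ka-0.298\min(t,\ka)\bigr).
\]
\end{prop}

The right side is nonnegative, so we may assume $c>0$. We first bound the degrees of line
subbundles.

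\subsection{Line subbundles}
Let $\mc{L}\subset\mc{N}$ be a line subbundle of degree $a$. It defines an effective divisor
$G\equiv 2K-aF$ on $S$, and
\begin{equation}\label{aG}
(2g-2)\,a=2\ka-K\cdot G.
\end{equation}
Let $R$ be the reduced union of the horizontal components of $G$, and let $R'$ be the reduced
union of those that occur with multiplicity at least two. Write
\[
R\cdot F=(2g-2)\sigma,\qquad R'\cdot F=(2g-2)\sigma',\qquad x=1+2\sigma,\qquad y=1+2\sigma'.
\]
On a general fiber, $G$ is the divisor of a conormal differential, and $R+R'$ has degree at
least $k_1+2k_2$. Since $n-g+2=2(g-1)-c+1$, Theorem~\ref{manyzeroes} yields
\begin{equation}\label{xy}
x+y\geq 6-\frac{2c}{g-1}\geq\frac{38}{7}.
\end{equation}

By Proposition~\ref{adjunction}, $G$ passes through the node of each of the $t$ one-nodal
fibers. Suppose that $t_0$ of these nodes lie on $R$. Each of the others lies on a vertical
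component of $G$. This is a component of a stable fiber, so $K$ has degree at least one on it.
As $K$ is nef, we obtain
\begin{equation}\label{KG}
K\cdot G\geq K\cdot R+K\cdot R'+(t-t_0).
\end{equation}

The differential of $f$ induces a section of $\om_R\ot f^*T_B=\mc{O}_R(K+R)$. This section is
nonzero on every component of $R$, and it vanishes at every critical point of $f$ that lies on
$R$. Hence
\[
(K+R)\cdot R\geq t_0 .
\]
On the other hand, $R-\sigma K$ has degree zero on fibers, so $(R-\sigma K)^2\leq0$ by the Hodge
index theorem. Eliminating $R^2$ gives
\[
(1+2\sigma)\,K\cdot R\geq\sigma^2\ka+t_0 .
\]
In the same way, $(1+2\sigma')K\cdot R'\geq\sigma'^2\ka$. Now
$\sigma^2/(1+2\sigma)=\frac14(x-2+x^{-1})$ and $x\geq1$, so \eqref{KG} implies
\begin{equation}\label{KG2}
K\cdot G\geq\frac{\ka}{4}\Bigl(x+y-4+\frac1x+\frac1y\Bigr)+\frac{\tau}{x},
\qquad\text{where }\tau=\min(t,\ka).
\end{equation}

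The right side of \eqref{KG2} is an affine function of $\tau\in[0,\ka]$, so it suffices to
estimate it at the endpoints. By the Cauchy--Schwarz inequality,
\[
\frac1x+\frac1y\geq\frac{4}{x+y}\qquad\text{and}\qquad
\frac5x+\frac1y\geq\frac{6+2\sqrt5}{x+y}.
\]
The resulting lower bounds increase with $x+y$ in the range \eqref{xy}. So at $\tau=0$ and at
$\tau=\ka$, respectively, the right side of \eqref{KG2} is at least
\[
\frac{\ka}{4}\Bigl(\frac{10}{7}+\frac{28}{38}\Bigr)\geq0.541\,\ka
\qquad\text{and}\qquad
\frac{\ka}{4}\Bigl(\frac{10}{7}+\frac{7(6+2\sqrt5)}{38}\Bigr)\geq0.839\,\ka .
\]
Therefore $K\cdot G\geq0.541\,\ka+0.298\,\tau$, and by \eqref{aG},
\begin{equation}\label{linebound}
(2g-2)\,a\leq1.459\,\ka-0.298\min(t,\ka).
\end{equation}

\subsection{Proof of Proposition~\ref{conormal}}
Let $\mc{N}_0\subset\mc{N}$ be the maximal destabilizing subbundle, of rank $r$ and slope
$\mu_0\geq(\deg\mc{N})/c$. Let $h=c_1(\mc{O}(1))$ on the projective bundle of lines in $\mc{N}_0$.
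Since $\mc{N}_0$ is semistable, $h+(\mu_0+\epsilon)F$ is ample for every rational $\epsilon>0$.
A general complete intersection of $r-1$ high multiples of this class is a smooth connected
curve $B'$, finite of some degree $d$ over $B$, and \'etale over the points of $\De$. The
tautological line subbundle of $\mc{N}|_{B'}$ has degree $d(\mu_0-(r-1)\epsilon)$.

Now $B'$ is again a test curve, and its invariants are $d\ka$ and $dt$. Applying
\eqref{linebound} to $B'$ and letting $\epsilon$ tend to zero, we see that \eqref{linebound} holds
on $B$ with $\mu_0$ in place of $a$. The proposition follows, because
$c/(2g-2)\leq1/7$. \qed

\section{Slope estimates via Gaussian maps}\label{gaussian}

The estimates obtained so far are useful only when $\ka$ is nearly as large as $\de$. In this
section we prove that it is.

\begin{thm}\label{slope}
Let $f:S\ra B$ be a relatively minimal fibration of genus $g\geq 4$ with reduced fibers, and let
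$m\geq1$. Suppose that some smooth fiber $C$ has $\mbox{\rm End}(JC)=\mb{Z}$ and gonality at
least $2m(m+1)$. Then
\[
\ka\geq\Bigl(1-\frac9m\Bigr)\de .
\]
\end{thm}

\subsection{Surjectivity along the diagonal}
Let $\De_C\subset C\times C$ be the diagonal, and let $K_1$ and $K_2$ be the two pullbacks of
$K_C$.

\begin{lem}\label{surjective}
For $C$ and $m$ as in Theorem~\ref{slope}, the evaluation map
\begin{equation}\label{eval}
H^0(K_C^2)\ot H^0(K_C^2)\longrightarrow H^0\bigl(\mc{O}_{m\De_C}(2K_1+2K_2)\bigr)
\end{equation}
is surjective.
\end{lem}

\begin{proof}
By Kawamata--Viehweg vanishing, it suffices to show that $L=K_1+K_2-m\De_C$ is nef and big. The
gonality of $C$ is at most $g$, so $2m(m+1)\leq g$. It follows that
\[
L^2=(2g-2)(4g-4-4m-m^2)>0,
\]
and that $L$ is positive on $\De_C$ and on the fibers of both projections.

Let $\Ga$ be any other irreducible curve, and let $1\leq d_1\leq d_2$ be its degrees over the two
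factors. As a correspondence, $\Ga$ acts on $JC$ as multiplication by some integer $-v$. The
classical formulas for correspondences of valence $v$ read
\[
\Ga\cdot\De_C=d_1+d_2+2gv,\qquad \Ga^2=2d_1d_2-2gv^2 .
\]
Suppose that
\[
L\cdot\Ga=(2g-2-m)(d_1+d_2)-2gmv<0 .
\]
Since $2g-2-m\geq g$, this forces $v\geq1$ and $d_1+d_2<2mv$. By adjunction and the
Riemann--Hurwitz formula, $\Ga^2+(2g-2)(d_1+d_2)\geq(2g-2)d_2$. Therefore
\[
2gv^2\leq2d_1d_2+(2g-2)d_1<2m^2v^2+2gmv\leq gv^2+2gmv,
\]
and so $v<2m$. But the effective divisors $\Ga(p)+vp$, for $p\in C$, are linearly equivalent to
one another and are not all equal. Their degree is $d_1+v<(m+1)v<2m(m+1)$. This contradicts the
hypothesis on the gonality.
\end{proof}

\subsection{A divisor class calculation}
Let $\mc{U}$ be the stack of connected reduced local complete intersection curves of genus $g$
with ample dualizing sheaf. Deformations of such a curve are unobstructed, and they map smoothly
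onto the product of the deformation spaces of its singularities. Over a general point of the
discriminant of an isolated complete intersection singularity there is a single node
\cite{Lo}. Hence $\mc{U}$ is smooth, and the open substack $\mc{U}^\circ\subset\Mbar_g$ of stable
curves with at most one node has complement of codimension at least two in $\mc{U}$.

Let $u$ denote the universal curve. The sheaves $u_*\om$ and $\mc{P}=u_*\om^2$ are vector bundles
on $\mc{U}$. We extend the classes $\la$, $\ka$ and $\de$ from $\Mbar_g$ to $\mc{U}$ by the rules
\[
\la=c_1(u_*\om),\qquad \ka=c_1(\mc{P})-\la,\qquad \de=12\la-\ka .
\]

Over $\mc{U}^\circ$, let $\mc{I}$ be the ideal of the diagonal in the fiber square of the
universal curve, and let $\mc{J}$ be the direct image of
$(\om^2\boxtimes\om^2)\ot\mc{O}/\mc{I}^m$. The maps \eqref{eval} globalize to a map
$\mc{P}\ot\mc{P}\ra\mc{J}$.

\begin{lem}\label{class}
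The sheaf $\mc{J}$ is locally free on $\mc{U}^\circ$, and
\[
c_1(\mc{J})=\frac m6\bigl(6\la+(m^2+9m+26)\ka-(m^2-1)\de\bigr).
\]
\end{lem}

\begin{proof}
Let $Z$ be the locus of nodes in the universal curve. Near $Z$ the family has the form $zw=s$.
In the coordinates $z'=z+\zeta$ and $w'=w+\vartheta$, its fiber square has equation
$w\zeta+z\vartheta+\zeta\vartheta=0$, and $\mc{I}=(\zeta,\vartheta)$. The associated graded
algebra is $\mc{O}[\zeta,\vartheta]/(w\zeta+z\vartheta)$, which is the Rees algebra of $(z,w)$.
Thus
\[
\mc{I}^j/\mc{I}^{j+1}\cong\mbox{Sym}^j\Omega_u\cong\mc{I}_Z^j\ot\om^j ,
\]
and these sheaves are flat over $\mc{U}^\circ$.

For $j\geq1$, the restriction of $\mbox{Sym}^j\Omega_u$ to a fiber surjects, with kernel of finite
length, onto the direct image of the $j$th power of the canonical bundle of the normalization.
Every component of the normalization has positive genus, because the fiber is stable with at
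most one node. Hence $\mc{I}_Z^j\ot\om^{j+4}$ has no first cohomology on any fiber, and the same
is true for $j=0$. So $\mc{J}$ has a filtration whose quotients are the vector bundles
$u_*(\mc{I}_Z^j\ot\om^{j+4})$, for $0\leq j<m$.

The sheaf $\mc{O}/\mc{I}_Z^j$ has length $\binom{j+1}{2}$ along $Z$. By Mumford's formula
\cite{Mu}, the $j$th quotient therefore has first Chern class
\[
\la+\binom{j+4}{2}\ka-\binom{j+1}{2}\de .
\]
Summing over $j$ gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{slope}}
Let $r$ be the rank of $\mc{J}$. Since $\mc{U}$ is smooth and $\mc{U}\setminus\mc{U}^\circ$ has
codimension at least two, $\det\mc{J}$ extends to a line bundle on $\mc{U}$ whose class is still
given by Lemma~\ref{class}. For the same reason, the map
\begin{equation}\label{plucker}
\textstyle\bigwedge^r(\mc{P}\ot\mc{P})\longrightarrow\det\mc{J}
\end{equation}
extends over $\mc{U}$.

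The relative canonical model of $S$ has only rational double points. Its fibers are reduced
local complete intersections with ample dualizing sheaf, so it defines a morphism
$B\ra\mc{U}$. Under this morphism, $\la$, $\ka$ and $\de$ pull back to the corresponding
invariants of $f$. By Lemma~\ref{surjective}, the pullback of \eqref{plucker} to $B$ is nonzero.
Its source is nef, because $f_*\om_f^2$ is nef \cite{Ka}. So $\det\mc{J}$ has nonnegative degree
on $B$. Substituting $6\la=\frac12(\ka+\de)$ in Lemma~\ref{class}, we obtain
\[
\Bigl(m^2+9m+\frac{53}{2}\Bigr)\ka\geq\Bigl(m^2-\frac32\Bigr)\de .
\]
The theorem follows, since
\[
(m-9)\Bigl(m^2+9m+\frac{53}{2}\Bigr)=m^3-\frac{109}{2}m-\frac{477}{2}
\leq m\Bigl(m^2-\frac32\Bigr).
\]
\qed

\section{The canonical class of the base}\label{conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
We have $n\geq19g/7$, and hence $c\leq\frac27(g-1)$. The curves with
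$\mbox{End}(JC)\neq\mb{Z}$ form a countable union of subvarieties of $\mc{M}_g$ of dimension at
most $2g-2$ \cite{CGT}. The curves of gonality $d$ depend on at most $2g+2d-5$ moduli. So a very
general fiber of $\pi$ has $\mbox{End}(JC)=\mb{Z}$, and its gonality exceeds
\[
\frac{n-2g}{2}\geq\frac{5g}{14}>2\cdot18000\cdot18001 .
\]
By Theorem~\ref{slope} with $m=18000$, every test curve satisfies
\begin{equation}\label{kappadelta}
\ka\geq\de-\frac{\de}{2000}.
\end{equation}
Since $t\leq\de$, it follows that $\min(t,\ka)\geq t-\de/2000$. Now combine
Propositions~\ref{adjunction} and~\ref{conormal}, using $\la+\ka=(13\ka+\de)/12$:
\[
\begin{split}
K_Y\cdot B&\geq\Bigl(\frac{13}{12}-\frac{1.459}{7}\Bigr)\ka-\frac23\de-\frac t4
+\frac{0.298}{7}\min(t,\ka)\\
&\geq0.8749\,\ka-\frac23\de-0.2075\,t-\frac{0.0425}{2000}\de\\
&\geq0.8749\,\ka-0.8742\,\de .
\end{split}
\]
By \eqref{kappadelta} we have $\de\leq1.00051\,\ka$, so the last line is at least $\ka/4000$.
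Moreover, $\la=(\ka+\de)/12\leq\ka/5$. We conclude that
\[
K_Y\cdot B\geq\frac{1}{800}\,\Lambda\cdot B
\]
for every test curve. By Lemma~\ref{testcurves}, $Y$ is of general type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{severi}]
Suppose the family has $n\geq 19g/7$ moduli. By Bertini's theorem, its restriction to a general
$\mb{P}^n\subset\mb{P}^N$ is a reduced family of maximal variation. But $\mb{P}^n$ is not of general
type.
\end{proof}

The loss in our constant occurs in Section~\ref{degree}. When $\ka=\de=t$, the argument needs
$\deg\mc{N}<\la$. We bound the slope of $\mc{N}$ by about $3.5\,\la/g$, one differential at a
time, whereas a bound of $\la/g$ would reach codimension $g-o(g)$. This suggests studying the
syzygies and the secant planes of the conormal series as a whole.

\medskip
\noindent{\bf Question:} Does Theorem~\ref{main} hold with $19/7$ replaced by $2+\epsilon$, for
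every $\epsilon>0$ and all sufficiently large $g$? Can the hypothesis that the fibers be reduced
be dropped?

\begin{thebibliography}{BCHM}
\small

\bibitem[BG]{BG} B. Bakker and S. Grushevsky, {\it The asymptotic slopes of $\Mbar_g$ and
$\overline{\mc{A}}_g$}, arXiv:2612.02343.

\bibitem[Be]{Be} A. Beauville, {\it L'in\'egalit\'e $p_g\geq 2q-4$ pour les surfaces de type
g\'en\'eral}, appendix to a paper of O. Debarre, Bull. Soc. Math. France {\bf 110} (1982).

\bibitem[BKN]{BKN} M. Bertola, D. Korotkin and C. Norton, {\it Symplectic geometry of the moduli
space of projective structures in homological coordinates}, Invent. Math. {\bf 210} (2017).

\bibitem[BEL]{BEL} A. Bertram, L. Ein and R. Lazarsfeld, {\it Surjectivity of Gaussian maps for
line bundles of large degree on curves}, Lecture Notes in Math. {\bf 1479}, Springer, 1991.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, {\it Existence of minimal
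models for varieties of log general type}, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, {\it The
pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira
dimension}, J. Algebraic Geom. {\bf 22} (2013).

\bibitem[CP]{CP} F. Campana and M. P\u{a}un, {\it Foliations with positive slopes and birational
stability of orbifold cotangent bundles}, Publ. Math. IH\'ES {\bf 129} (2019).

\bibitem[CGT]{CGT} C. Ciliberto, G. van der Geer and M. Teixidor i Bigas, {\it On the number of
parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic Geom.
{\bf 1} (1992).

\bibitem[CH]{CH} M. Cornalba and J. Harris, {\it Divisor classes associated to families of stable
varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup.
{\bf 21} (1988).

\bibitem[C]{C} E. Cotterill, {\it Effective divisors on $\Mbar_g$ associated to curves with
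exceptional secant planes}, arXiv:1004.0327.

\bibitem[CU]{CU} F. Cukierman and D. Ulmer, {\it Curves of genus ten on $K3$ surfaces},
Compositio Math. {\bf 89} (1993).

\bibitem[E]{E} L. Ein, {\it Subvarieties of generic complete intersections}, Invent. Math.
{\bf 94} (1988).

\bibitem[EH]{EH} D. Eisenbud and J. Harris, {\it The Kodaira dimension of the moduli space of
curves of genus $\geq 23$}, Invent. Math. {\bf 90} (1987).

\bibitem[Fa]{Fa} G. Farkas, {\it Non-abelian Brill--Noether divisors and the Kodaira dimension of
$\Mbar_{19}$ and $\Mbar_{20}$}, arXiv:2612.45211.

\bibitem[FJP]{FJP} G. Farkas, D. Jensen and S. Payne, {\it The Kodaira dimensions of $\Mbar_{22}$
and $\Mbar_{23}$}, arXiv:2005.00622.

\bibitem[FV]{FV} G. Farkas and A. Verra, {\it The moduli space of curves of genus $16$ is
uniruled}, arXiv:2610.12364.

\bibitem[HM]{HM} J. Harris and D. Mumford, {\it On the Kodaira dimension of the moduli space of
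curves}, Invent. Math. {\bf 67} (1982).

\bibitem[Ka]{Ka} Y. Kawamata, {\it Kodaira dimension of algebraic fiber spaces over curves},
Invent. Math. {\bf 66} (1982).

\bibitem[Ko]{Ko} J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Lo]{Lo} E. Looijenga, {\it Isolated singular points on complete intersections},
Cambridge University Press, 1984.

\bibitem[Mu]{Mu} D. Mumford, {\it Stability of projective varieties}, Enseign. Math. {\bf 23}
(1977).

\bibitem[Ve]{Ve} W. Veech, {\it Moduli spaces of quadratic differentials}, J. Analyse Math.
{\bf 55} (1990).

\bibitem[VZ]{VZ} E. Viehweg and K. Zuo, {\it Base spaces of non-isotrivial families of smooth
minimal models}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[V]{V} C. Voisin, {\it On a conjecture of Clemens on rational curves on hypersurfaces},
J. Differential Geom. {\bf 44} (1996).

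\bibitem[X]{X} G. Xiao, {\it Fibered algebraic surfaces with low slope}, Math. Ann. {\bf 276}
(1987).

\end{thebibliography}

\end{document}
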